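\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\newcommand{\Teich}{\operatorname{Teich}}
\newcommand{\Ext}{\operatorname{Ext}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dwp}{d_{\rm WP}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\eproof}{$\Box$ \medskip}

\begin{document}

\title{\bf \Large Renormalized volume and the realization of measured foliations at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Each end of a quasifuchsian manifold carries a measured foliation, the horizontal foliation of the Schwarzian derivative of its uniformizing map. Schlenker asked whether these foliations can be prescribed, as bending laminations can. We show that a filling pair of measured foliations occurs if and only if every closed leaf has weight less than $\pi\sqrt{3/2}$. Realization was previously known only near the Fuchsian locus. For a Bers slice, and for the deformation space of an acylindrical manifold, the same inequality describes exactly the foliations that occur. We find the manifolds by minimizing renormalized volume plus half of extremal length. The proof adapts the method of descent with surgery that Bridgeman, Brock and Bromberg introduced for the Weil-Petersson gradient flow of renormalized volume.
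\end{abstract}

\section{Introduction}

A convex co-compact hyperbolic 3-manifold $M$ has two natural boundaries, the boundary of its convex core and its conformal boundary $\partial_cM$. It is a basic problem to decide which geometric data on them can be prescribed. On the convex core the best known invariant is the {\em bending lamination}. Bonahon and Otal \cite{BO} showed that two measured laminations on a closed surface $S$ are the bending laminations of a non-Fuchsian quasifuchsian manifold if and only if they fill $S$ and have no closed leaf of weight $\ge\pi$. Dular and Schlenker \cite{DS} later showed that this manifold is unique.

The bending lamination has a counterpart at infinity. Assume that $M$ has incompressible boundary, so that each component $\Omega$ of the domain of discontinuity has a Riemann map $\Omega\to\mathbb H^2$. The Schwarzian derivatives of these maps descend to a holomorphic quadratic differential $q_M$ on $\partial_cM$. Its horizontal measured foliation is the {\em measured foliation at infinity} of $M$. Schlenker \cite{Sch1,Sch2} observed that this foliation enters the variation of the {\em renormalized volume} $V_R$ just as the bending lamination enters the variation of the dual volume of the convex core. He asked whether a filling pair of measured foliations can be realized at infinity by a quasifuchsian manifold, and if so whether uniquely.

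To our knowledge, the answers so far are all perturbative. Choudhury \cite{Ch}, following work of Bonahon \cite{Bon2} on bending, realized $(tF_+,tF_-)$ for a filling pair of arational foliations and all sufficiently small $t>0$. Choudhury and Markovi\'c \cite{CM} did the same for every filling pair. They also showed that the foliations at infinity of a nearly Fuchsian manifold fill. In this paper we settle the existence part of Schlenker's question.

\begin{bigtheorem}\label{main}
Let $S$ be a closed surface of genus $g\ge2$ and let $F_+$, $F_-$ be measured foliations that fill $S$. There is a quasifuchsian manifold whose measured foliations at infinity are $F_+$ and $F_-$ if and only if every closed leaf of $F_+$ and of $F_-$ has weight less than $\pi\sqrt{3/2}$.
\end{bigtheorem}

In particular, a filling pair without closed leaves is realized at every scale, and almost every pair of measured foliations is realized. We call a measured foliation {\em admissible} if all of its closed leaves have weight less than $\pi\sqrt{3/2}$. When there are no essential cylinders to cross, the filling hypothesis disappears and we obtain a complete description.

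\begin{bigtheorem}\label{acyl}
\begin{enumerate}
\item Let $N$ be a compact, orientable, hyperbolizable, acylindrical 3-manifold whose boundary is non-empty and contains no tori. A measured foliation on $\partial N$ is the foliation at infinity of a convex co-compact structure on $N$ if and only if it is admissible.
\item Fix $Y\in\Teich(S)$. A measured foliation on $S$ is the foliation at infinity of the $X$-end of $Q(X,Y)$, for some $X\in\Teich(S)$, if and only if it is admissible.
\end{enumerate}
\end{bigtheorem}

Both theorems come from a variational principle. Let $\Sigma$ be the part of the boundary on which the foliation $F$ is prescribed, and let $M_X$ be the manifold with conformal structure $X$ on $\Sigma$. Define
$$E_F(X)=V_R(M_X)+\frac12\Ext_X(F),$$
where $\Ext$ is extremal length. By Schlenker's form of the variational formula \cite{Sch1}, the critical points of $E_F$ are the manifolds that realize $F$.

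\begin{bigtheorem}\label{minimum}
In each of the settings of Theorems \ref{main} and \ref{acyl}, the function $E_F$ attains its infimum on $\Teich(\Sigma)$ if and only if $F$ is admissible. In the setting of Theorem \ref{main}, a minimizing manifold $M$ satisfies
$$V_R(M)+\frac12\int_{\partial_cM}|q_M|\le i(F_+,F_-).$$
\end{bigtheorem}

\subsection{Descent with surgery}

Our starting point is the work of Bridgeman, Brock and Bromberg \cite{BBB}, which treats $V_R$ itself, that is, the case $F=0$. They descend along the Weil-Petersson gradient of $V_R$, which is given by the Schwarzian. The descent may stall at a noded surface in the Weil-Petersson completion. They show that the nodes can then be opened in a way that lowers $V_R$, and after this {\em surgery} the descent continues. The outcome is a linear lower bound for $V_R$ in terms of Weil-Petersson distance.

We use both their bound and their method. The function $E_F$ is in general not proper. However, the linear bound and the filling hypothesis show that a sequence can leave every compact set with $E_F$ bounded only by degenerating along a curve $\alpha$ with $i(\alpha,F)=0$. This can happen in two ways, and each has its own surgery.

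\begin{itemize}
\item The curve $\alpha$ is pinched on the conformal boundary. We open the node by flowing along the Weil-Petersson gradient of the length of $\alpha$, with a small correction in the twist. Extremal length resists this deformation, so knowing that $V_R$ decreases is no longer enough. We need the exact rate.

\item The conformal boundary twists infinitely often about $\alpha$, and a rank two cusp forms. We change the Dehn filling of this cusp to a shorter one. This lowers $V_R$ and does not affect extremal length.
\end{itemize}

In both cases $E_F$ drops by a definite amount, so a minimizing sequence cannot degenerate.

\subsection{The constant}

The number $\pi\sqrt{3/2}$ appears for two separate reasons. The Kraus-Nehari bound shows in a few lines that no larger weight can occur (Proposition \ref{necessary}). In the other direction, suppose that we open a node $\alpha$ of weight $h$ until it has small length $\ell$. With the best choice of twist, the change in $E_F$ is to first order
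$$\left(-\frac{3\pi}{4}+\frac{h^2}{2\pi}\right)\ell ,$$
which is negative exactly when $h<\pi\sqrt{3/2}$. The two thresholds agree because the uniformizing map near such a node is asymptotic to the Koebe function, which is extremal for the Kraus-Nehari bound. The description of the Schwarzian in a thin collar by a single ratio of lengths is taken from the limiting model of Bridgeman, Bromberg and Vargas Pallete \cite{BBV}. We prove the version we need in Lemma \ref{mean}.

\subsection{Questions}

We do not settle the uniqueness part of Schlenker's question. In the present terms it reads:

\begin{question}
Can $E_F$ have more than one critical point?
\end{question}

Theorem \ref{main} also says nothing about pairs that do not fill. A positive answer to the next question, also due to Schlenker, would make it a description of all pairs that occur.

\begin{question}
Do the foliations at infinity of every non-Fuchsian quasifuchsian manifold fill?
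\end{question}

\section{Background and notation}

All surfaces are closed and oriented, with components of genus at least two. A {\em curve} is an isotopy class of essential simple closed curves. We write $\ell_X(\alpha)$ for hyperbolic length and $T_\alpha$ for the Dehn twist about $\alpha$.

\subsubsection*{Quadratic differentials and measured foliations}

The pairing of a quadratic differential $\psi(z)dz^2$ with a Beltrami differential $\mu(z)d\bar z/dz$ is $\int\psi\mu=\int\psi(z)\mu(z)\,dx\,dy$. The {\em horizontal foliation} of a holomorphic $\psi$ has leaves along which $\psi>0$ and transverse measure $|\Im\sqrt\psi|$. We allow the zero foliation. The {\em weight} of a curve $\alpha$ in a measured foliation $F$ is the transverse measure of the maximal cylinder of closed leaves homotopic to $\alpha$, and is zero if there is no such cylinder. Two measured foliations {\em fill} if $i(F_+,G)+i(F_-,G)>0$ for every measured foliation $G\ne0$.

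\begin{theorem}[Hubbard-Masur \cite{HM}, Gardiner \cite{Gar}]\label{gardiner}
For each $X$ and $F$ there is a unique holomorphic quadratic differential $q_F$ on $X$ with horizontal foliation $F$. The extremal length $\Ext_X(F)=\int_X|q_F|$ is a $C^1$ function of $X$, and
$$d\Ext(F)(\mu)=2\Re\int_X q_F\,\mu .$$
\end{theorem}

We will use the standard inequalities (see \cite{GM,Mas})
\begin{equation}\label{extineq}
i(F,G)^2\le\Ext_X(F)\Ext_X(G),\quad
\ell_X(F)^2\le 2\pi|\chi(X)|\Ext_X(F),\quad
\Ext_X(\alpha)\le\tfrac12\ell_X(\alpha)e^{\ell_X(\alpha)/2}.
\end{equation}

\subsubsection*{Renormalized volume}

Let $M$ be convex co-compact with incompressible boundary. The Kraus-Nehari bound says that $|q_M|$ is at most $\frac32$ times the hyperbolic area form of $\partial_cM$. We note that $q_M=-\phi_M$, where $\phi_M$ is the Schwarzian of the inverse map $\mathbb H^2\to\Omega$ used in \cite{BBB}. The definition of $V_R$ is recalled in the appendix. Until then we need only the following two theorems.

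\begin{theorem}[\cite{TT,KS}]\label{variational}
The renormalized volume is a smooth function of the conformal boundary, and
$$dV_R(\mu)=-\Re\int_{\partial_cM}q_M\,\mu .$$
\end{theorem}

By the Kraus-Nehari bound, $V_R$ is therefore Lipschitz for both the Teichm\"uller and the Weil-Petersson metric. Let $V_C$ denote the volume of the convex core.

\begin{theorem}[Bridgeman-Brock-Bromberg, {\cite[Theorems A and B]{BBB}}]\label{bbb}
There are constants $a,b>0$, depending only on the topology of the boundary, such that the following holds. For quasifuchsian manifolds,
$$V_R(Q(X,Y))\ge a\,\dwp(X,Y)-b\qquad\mbox{and}\qquad V_C(Q(X,Y))\le b\,\dwp(X,Y)+b .$$
If $N$ is acylindrical and $M_{\rm geod}$ is the structure on $N$ whose convex core has totally geodesic boundary, then
$$V_R(M)-V_R(M_{\rm geod})\ge a\,\dwp(\partial_cM,\partial_cM_{\rm geod})-b .$$
\end{theorem}

\subsubsection*{Subsurface projections}

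For $X\in\Teich(S)$ and an essential subsurface $W$, let $\pi_W(X)$ be the projection of a shortest marking of $X$ to the curve complex of $W$. Let $d_W(X,Y)$ be the distance between $\pi_W(X)$ and $\pi_W(Y)$; see \cite{MM,BBCM}. When $W$ is an annulus with core $\alpha$ we write $\pi_\alpha$ and $d_\alpha$. The curve complex of an annulus is quasi-isometric to $\mathbb Z$, and up to bounded error $T_\alpha^k$ acts on it as translation by $k$. The Weil-Petersson metric is quasi-isometric to the pants graph \cite{Br}, so
\begin{equation}\label{nonannular}
d_W(X,Y)\le C\,\dwp(X,Y)+C\qquad\mbox{for all non-annular }W,
\end{equation}
where $C$ depends only on $S$. We need one direction of the length bound theorem of Minsky and Brock-Canary-Minsky.

\begin{theorem}[\cite{BCM}; see {\cite[Theorem 2.2]{BBCM}}]\label{lengthbound}
Given $S$ and $K$ there is an $\epsilon>0$ such that the following holds. If the geodesic representative of a curve $\alpha$ in $Q(X,Y)$ has length less than $\epsilon$, then
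$$\max\Big\{\frac1{\ell_X(\alpha)},\ \frac1{\ell_Y(\alpha)},\ d_\alpha(X,Y),\ \sup_W d_W(X,Y)\Big\}>K,$$
where $W$ ranges over the non-annular subsurfaces with $\alpha\subset\partial W$.
\end{theorem}

\section{The Schwarzian in a collar}\label{collars}

In this section $M$ is convex co-compact with incompressible boundary and $X$ is a component of $\partial_cM$. We let $Q=Q(X,Y)$ be the quasifuchsian cover associated to $X$. Fix a curve $\alpha$ on $X$ and set
$$\ell=\ell_X(\alpha),\qquad m=\pi/\ell .$$
The annular cover of $X$ associated to $\alpha$ has modulus $m$. We write it as the quotient of the strip $\{0<\Im\zeta<\pi\}$ by $\zeta\mapsto\zeta+\ell$. The hyperbolic metric is $|d\zeta|/\sin(\Im\zeta)$.

We begin with the easy direction of our theorems.

\begin{prop}\label{necessary}
The measured foliation at infinity of $M$ is admissible.
\end{prop}

\pf Suppose that $q_M$ has a horizontal cylinder homotopic to $\alpha$, of height $h$ and circumference $L$. It lifts to a proper subannulus of the annular cover, so $h/L<\pi/\ell$. The closed leaves minimize $|q_M|^{1/2}$-length in their homotopy class. Comparing them with the hyperbolic geodesic and applying the Kraus-Nehari bound gives $L\le\sqrt{3/2}\,\ell$. Therefore $h<\pi\sqrt{3/2}$. \eproof

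For the rest of the section we assume that $\ell$ is less than a small universal constant. By the collar lemma the annulus
$$\mathcal C=\{\ell<\Im\zeta<\pi-\ell\}/\ell\mathbb Z$$
embeds in $X$. If $\psi$ is an $\ell$-periodic holomorphic function on the strip, its mean over a horizontal period does not depend on the height. We denote it by $\langle\psi\rangle$. We use the same notation for a holomorphic quadratic differential $\psi(\zeta)d\zeta^2$ lifted from $X$.

Let $\nu$ be the Beltrami differential that equals $d\bar\zeta/d\zeta$ on $\mathcal C$ and vanishes elsewhere. Then
\begin{equation}\label{pairing}
\int_X\psi\,\nu=(\pi-2\ell)\,\ell\,\langle\psi\rangle .
\end{equation}
The Fenchel-Nielsen twist along $\alpha$, at the rate of one Dehn twist per unit time, is realized by the shear $\zeta\mapsto\zeta+t\ell(\Im\zeta-\ell)/(\pi-2\ell)$ on $\mathcal C$. Its tangent vector is therefore
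\begin{equation}\label{twist}
\tau=\frac{i\ell}{2(\pi-2\ell)}\,\nu .
\end{equation}
In particular $\nu$ defines a smooth vector field on the part of Teichm\"uller space where $\alpha$ is short. By Wolpert's duality it is a multiple of the Weil-Petersson gradient of $\ell$.

\subsection{The Hubbard-Masur differential}

\begin{lemma}\label{hm}
Given $B,\eta>0$ there is an $\ell_0>0$ such that the following holds. Assume that $\ell<\ell_0$, that $\Ext_X(F)\le B$, that $i(\alpha,F)=0$, and that $\alpha$ has weight $h\le4$ in $F$. Then
$$|\langle q_F\rangle|\le\frac{h^2}{\pi^2}+\eta .$$
\end{lemma}

\pf Let $b=\langle q_F\rangle$. We can assume that $|b|\ge\eta$. Fix a small $s>0$. Below, $o(1)$ denotes a quantity that tends to zero with $\ell$, at a rate depending only on $B$, $\eta$ and $s$.

Expand $q_F=\sum b_ke^{2\pi ik\zeta/\ell}$. As $\int_{\mathcal C}|q_F|\le B$, there is a height in $[s/4,s/2]$ at which the integral of $|q_F|$ over a horizontal period is at most $4B/s$. It follows that for $k>0$ and $\Im\zeta\ge s$,
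$$\left|b_ke^{2\pi ik\zeta/\ell}\right|\le\frac{4B}{s\ell}\,e^{-\pi ks/\ell}.$$
The terms with $k<0$ are bounded in the same way from the other end of the collar. Therefore $q_F=b(1+o(1))$ on the strip $\{s\le\Im\zeta\le\pi-s\}$.

On this strip $q_F$ has a periodic square root. Let $w$ be a primitive of it. Then $w'=\sqrt b\,(1+o(1))$, so $w$ is injective, and
$$w(\zeta+\ell)=w(\zeta)+L\qquad\mbox{with}\qquad L=\ell\sqrt b\,(1+o(1)).$$
If $2s\le\Im\zeta_0\le\pi-2s$, the straight segment from $w(\zeta_0)$ to $w(\zeta_0)+L$ lies in the image of the strip. It projects to a closed, non-singular $q_F$-geodesic through $\zeta_0$ that is homotopic to $\alpha$. Such a geodesic realizes the intersection number with $F$, so $|\Im L|=i(\alpha,F)=0$.

These geodesics are therefore closed leaves, and the argument of $\pm\sqrt b$ is $o(1)$. The vertical segment from height $2s$ to height $\pi-2s$ crosses each of them once, so
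$$h\ge\sqrt{|b|}\,(\pi-4s)(1-o(1)).$$
The lemma follows by choosing $s$ small and then $\ell_0$ small. \eproof

\subsection{The quotient torus}

Let $f$ be the developing map from the strip onto the component $\Omega_X$ of the domain of discontinuity. We normalize so that $\alpha$ has repelling fixed point $0$ and attracting fixed point $\infty$. As $f$ omits these two points it has a logarithm, and
$$\log f(\zeta+\ell)=\log f(\zeta)+\lambda,$$
where $\lambda$ is a branch of the complex length of $\alpha$ with $\Re\lambda>0$. In the coordinate $u=(\log z)/\lambda$, the quotient of $\mathbb C^*$ by $\alpha$ is the flat torus
$$\mathbb T=\mathbb C/(\mathbb Z+\omega\mathbb Z),\qquad\omega=2\pi i/\lambda .$$
The annular covers of $X$ and $Y$ embed disjointly in $\mathbb T$, and their cores are homotopic to the horizontal circles. Comparing moduli gives Bers' inequality in the form used by McMullen \cite{McM}:
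\begin{equation}\label{bers}
\Im\omega\ge m,\qquad\mbox{and therefore}\qquad|\lambda|\le2\ell .
\end{equation}

\begin{lemma}\label{mean}
Let $c=\lambda/\ell=2im/\omega$. Then
$$\langle q_M\rangle=\frac{c^2-1}{2}+O(\ell^2),$$
where the implied constant is universal.
\end{lemma}

\pf The Riemann map of $\Omega_X$ composed with $f$ is $\zeta\mapsto e^\zeta$. By the composition rule for Schwarzians, $Sf=-\frac12-q_M$ in the coordinate $\zeta$. Hence $f$ is a ratio of two solutions of
$$y''=Py,\qquad P=\frac14+\frac{q_M}{2},$$
and the monodromy of this equation over a period has trace $\pm2\cosh(\lambda/2)$.

On the line $\Im\zeta=\pi/2$ we have $|q_M|\le\frac32$. Let $y_1$ and $y_2$ be the solutions along this line with initial data $(1,0)$ and $(0,1)$. One step of Picard iteration gives
$$y_1(\ell)=1+\int_0^\ell(\ell-x)P\,dx+O(\ell^4),\qquad y_2'(\ell)=1+\int_0^\ell xP\,dx+O(\ell^4).$$
The trace is therefore $2+\ell^2\langle P\rangle+O(\ell^4)$. By \eqref{bers} the sign above is positive and $2\cosh(\lambda/2)=2+\lambda^2/4+O(\ell^4)$. Comparing the two expressions gives the result. \eproof

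To apply this we need a converse to \eqref{bers}. Estimates for $\omega$ with a multiplicative error are part of \cite{BCM}, but we need an additive one.

\begin{lemma}\label{reverse}
There is a universal constant $C_0$ such that
$$\Im\omega\le m+\frac{\pi}{\ell_Y(\alpha)}+C_0\left(1+V_C(Q)\right).$$
\end{lemma}

\pf Let $\Lambda$ be the limit set of $Q$. Let $I\subset\mathbb R/(\Im\omega)\mathbb Z$ be the set of heights at which the horizontal circle in $\mathbb T$ meets the image of $\Lambda\setminus\{0,\infty\}$. The complement of $I$ corresponds to disjoint flat annuli, each contained in the annular cover of $X$ or of $Y$. By the Gr\"otzsch inequality,
$$\Im\omega-|I|\le m+\pi/\ell_Y(\alpha).$$
It remains to bound $|I|$. As $\Lambda\setminus\{0,\infty\}$ has two components, $I$ is a union of at most two arcs. If $I'$ is the set of $y$ with $[y-10,y+10]\subset I$, then $|I|\le|I'|+40$.

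We work in the upper half space $\mathbb C\times(0,\infty)$. Suppose that $z=\sum\theta_jz_j$ is a convex combination of points $z_j\in\Lambda\cap\mathbb C$ and that $t\ge\max|z_j-z|$. We claim that $(z,t)$ is in the convex hull of $\Lambda$. If not, then since $\infty\in\Lambda$ there is a hemisphere, with center $a$ and radius $r$, such that $|z-a|^2+t^2<r^2$ and $|z_j-a|\ge r$ for all $j$. This contradicts
$$\sum\theta_j|z_j-a|^2=|z-a|^2+\sum\theta_j|z_j-z|^2\le|z-a|^2+t^2 .$$

Now let $z=e^{\lambda u}$ with $\Im u\in I'$. The preimage of $\Lambda$ in the $u$-plane is invariant under translation by $1$. Each of the three points $u+10e^{2\pi ij/3}$ is therefore within $\frac12$ of a point $u_j$ with $z_j=e^{\lambda u_j}\in\Lambda$. We have $z_j-z=\lambda z\,(u_j-u+O(|\lambda|))$, and $|\lambda|$ is small by \eqref{bers}. Hence $z$ lies in the triangle spanned by the $z_j$, and $|z_j-z|\le12|\lambda z|$. By the claim, for any $K\ge12$ the convex hull contains the $\alpha$-invariant region
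$$R=\left\{(z,t)\ \big|\ z=e^{\lambda u},\ \Im u\in I',\ K|\lambda z|\le t\le2K|\lambda z|\right\}.$$
The isometry $\alpha$ moves each point of $R$ a distance at most $|\lambda|+2/K$. Fix a universal $K$ so that this is less than the Margulis constant. As $\alpha$ is primitive, $R/\langle\alpha\rangle$ then embeds in the convex core of $Q$. Its volume is $3|I'|/(8K^2)$, and the lemma follows. \eproof

We regard $\omega$ as a holomorphic function of the conformal boundary of $M$.

\begin{lemma}\label{domega}
If $\Im\omega\le m+A$ then
$$|d\omega(\nu)+2im|\le4A+8 .$$
\end{lemma}

\pf Lift $\nu$ to an invariant Beltrami differential on the sphere and push it down to a Beltrami differential $\hat\nu$ on $\mathbb T$. The variational formula for the modulus of a torus is
$$d\omega(\nu)=-2i\int_{\mathbb T}\hat\nu\,du^2 .$$
Let $p=du/d\zeta$ on the strip, so that $\langle p\rangle=1/\ell$. The annular cover of $X$ embeds in $\mathbb T$, which has area $\Im\omega$. Its image has area
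$$\int|p|^2=m+\int|p-1/\ell|^2,$$
and so $\int|p-1/\ell|^2\le A$. The image of $\mathcal C$ under this embedding contributes
$$\int_{\mathcal C}p^2=(m-2)+\int_{\mathcal C}(p-1/\ell)^2$$
to the integral, and it has area at least $m-2$. The rest of $\mathbb T$ has area at most $A+2$, and $|\hat\nu|\le1$ there. Therefore $\left|\int_{\mathbb T}\hat\nu\,du^2-m\right|\le2A+4$. \eproof

\section{Sublevel sets}

We treat the following three settings together.
\begin{enumerate}
\item[(I)] $N=S\times[0,1]$, $\Sigma=\partial N$, and $F=(F_+,F_-)$ is a filling pair.
\item[(II)] $N=S\times[0,1]$, $\Sigma=S\times\{1\}$, and the conformal structure on $S\times\{0\}$ is fixed.
\item[(III)] $N$ is acylindrical, as in Theorem \ref{acyl}, and $\Sigma=\partial N$.
\end{enumerate}
In each case the deformation space is parameterized by $\Teich(\Sigma)$, and $F$ is a measured foliation on $\Sigma$. We write $E=E_F$. By Theorems \ref{gardiner} and \ref{variational},
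\begin{equation}\label{dE}
dE(\mu)=\Re\int_X(q_F-q_{M_X})\,\mu .
\end{equation}
So $X$ is a critical point of $E$ if and only if the foliation at infinity of $M_X$ on $\Sigma$ is $F$.

For a component $S$ of $\Sigma$, let $Q(X_S,\sigma_S(X))$ be the associated quasifuchsian cover of $M_X$. In (I), $\sigma_S(X)$ is the structure on the other boundary component. In (II) it is constant. In (III) it is a component of the skinning map, and it stays in a compact subset of $\Teich(S)$ by Thurston's bounded image theorem (see \cite{Kent}).

\begin{lemma}\label{sublevel}
The function $E$ is bounded below. On each of its sublevel sets, the quantities
$$\Ext_X(F),\qquad\dwp(X_S,\sigma_S(X)),\qquad V_C\big(Q(X_S,\sigma_S(X))\big)$$
are bounded above.
\end{lemma}

\pf By Theorem \ref{bbb}, $V_R$ is bounded below. On a sublevel set both terms of $E$ are therefore bounded above. In (I) and (II) the bound on distance is then immediate from Theorem \ref{bbb}. In (III) that theorem bounds the distance from $X$ to $\partial_cM_{\rm geod}$, and $\sigma_S(X)$ lies in a compact set. The bound on volume follows from the bound on distance, again by Theorem \ref{bbb}. \eproof

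We say that a curve $\alpha$ is {\em steady} on a subset of $\Teich(S)$ if, on that subset, the length of $\alpha$ is bounded away from zero and $\pi_\alpha$ has bounded image. Every curve is steady on a compact set.

\begin{lemma}\label{steady}
If $i(\alpha,G)>0$ then $\alpha$ is steady on $\{Z\ |\ \Ext_Z(G)\le B\}$ for every $B$.
\end{lemma}

\pf The lower bound on $\ell_Z(\alpha)$ follows from the first and third inequalities in \eqref{extineq}. Given this bound, a shortest marking of $Z$ contains a curve $\beta$ of bounded length that crosses $\alpha$. Indeed, either $\alpha$ crosses a curve of the underlying pants decomposition, or it is one of those curves and we take its transversal. By \eqref{extineq} again, $i(\beta,G)$ is bounded.

Suppose that a sequence of such curves $\beta_n$ has unbounded projection to the annulus. In a fixed hyperbolic metric, their geodesic representatives then contain segments that wind more and more times around $\alpha$ in smaller and smaller neighborhoods of it. As $i(\alpha,G)>0$, this gives $i(\beta_n,G)\to\infty$, a contradiction. \eproof

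A curve $\alpha$ on a component $S$ of $\Sigma$ is {\em free} if $i(\alpha,F)=0$ and $\alpha$ is steady on the image under $\sigma_S$ of every sublevel set of $E$. The first condition implies that $T_\alpha$ fixes $F$, so $\Ext_X(F)$ is invariant under $T_\alpha$.

\begin{prop}\label{escape}
Let $X^n\in\Teich(\Sigma)$ be a sequence with $E(X^n)$ bounded and with no convergent subsequence. After passing to a subsequence, there is a free curve $\alpha$ such that either
\begin{enumerate}
\item $\ell_{X^n}(\alpha)\to0$, or
\item $\ell_{X^n}(\alpha)$ is bounded away from zero and $\pi_\alpha(X^n)$ leaves every bounded set.
\end{enumerate}
\end{prop}

\pf We pass to subsequences without further comment. Choose a component $S$ such that $X^n_S$ leaves every compact set. Let $Y^n=\sigma_S(X^n)$ and $Q_n=Q(X^n_S,Y^n)$.

The manifolds $Q_n$ converge algebraically. In (II) and (III) this is Bers' compactness theorem, since $Y^n$ lies in a compact set. In (I), Lemma \ref{sublevel} and \eqref{extineq} bound the hyperbolic lengths of $F_+$ and $F_-$ on the two components of the conformal boundary. As these foliations fill, convergence is Thurston's double limit theorem \cite{Th}. The limit is not quasifuchsian, since quasifuchsian space is open and $X^n_S$ diverges.

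Suppose that the limit has no parabolics. By \cite{Bon1} it has a degenerate end, and so for some $L$ it contains infinitely many primitive closed geodesics of length less than $L$. The number of such geodesics in $Q_n$ then tends to infinity. But this number is bounded in terms of $L$, $S$ and $V_C(Q_n)$ by \cite[Lemma 4.8]{Br}, which contradicts Lemma \ref{sublevel}.

The limit therefore has a parabolic, and by \cite{Bon1} there is a simple one. So there is a curve $\alpha$ whose length in $Q_n$ tends to zero. By Lemma \ref{sublevel} and \eqref{nonannular}, the projections $d_W(X^n_S,Y^n)$ to non-annular subsurfaces are bounded. Theorem \ref{lengthbound} then shows that $\alpha$ is not steady on both $\{X^n_S\}$ and $\{Y^n\}$.

In (II) and (III), $\alpha$ is steady on the whole image of $\sigma_S$, so it is not steady on $\{X_S^n\}$. In (I) we can assume that it is not steady on $\{X^n_S\}$ by exchanging the two boundary components. This gives one of the two alternatives, and by Lemma \ref{steady} it also gives $i(\alpha,F)=0$.

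It remains to check that $\alpha$ is free in (I). As $F_+$ and $F_-$ fill, $\alpha$ crosses the foliation on the other boundary component. Lemmas \ref{sublevel} and \ref{steady} then give the required steadiness. \eproof

\section{The two surgeries}

\subsubsection*{Opening a node}

\begin{prop}\label{open}
Assume that $F$ is admissible and $\alpha$ is free. Given $E_0$, there are $\delta,\ell_0>0$ such that if $E(X)\le E_0$ and $\ell_X(\alpha)<\ell_0$, then there is an $X'$ with $E(X')\le E(X)-\delta$.
\end{prop}

\pf We use the notation of Section \ref{collars}, with $\ell$, $m$, $\omega$ and $\nu$ regarded as functions of the point in $\Teich(\Sigma)$. Implied constants may depend on $F$, $\alpha$ and $E_0$. Let $h$ be the weight of $\alpha$ in $F$, and define $\eta>0$ by
$$3\eta=\frac32-\frac{h^2}{\pi^2}.$$
For a small $\ell_1>0$, to be chosen below, let
$$U=\{E<E_0+1\}\cap\{\ell<\ell_1\}.$$
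As $\alpha$ is free, Lemmas \ref{reverse} and \ref{sublevel} give a constant $A$, independent of $\ell_1$, such that on the closure of $U$
\begin{equation}\label{window}
m\le\Im\omega\le m+A .
\end{equation}
By Lemma \ref{domega} and \eqref{twist}, on $U$ we have
\begin{equation}\label{derivs}
d\omega(\nu)=-2im\,(1+O(\ell)),\qquad d\omega(\tau)=1+O(\ell).
\end{equation}
If $\ell_1$ is small then Lemma \ref{hm} also gives
\begin{equation}\label{qF}
|\langle q_F\rangle|\le\frac32-2\eta\qquad\mbox{on }U.
\end{equation}

We first choose the twist. Let $X_t$, $t\in\mathbb R$, be the Fenchel-Nielsen twist path through $X$. The length $\ell$ is constant along it. The point $X$ is within Weil-Petersson distance $O(\sqrt\ell)$ of the stratum of the completion where $\alpha$ is a node \cite{Wol}. As $T_\alpha$ is an isometry that fixes this stratum pointwise, $\dwp(X,X_k)=O(\sqrt\ell)$ uniformly over all integers $k$. Since $V_R$ is Lipschitz and $\Ext(F)$ is $T_\alpha$-invariant, $E(X_k)\le E(X)+O(\sqrt\ell)$.

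By \eqref{twist}, every $X_t$ is within Teichm\"uller distance $O(\ell)$ of some $X_k$. Both $V_R$ and the logarithm of a non-zero extremal length are Lipschitz in that metric. Hence
$$E(X_t)\le E(X)+O(\sqrt\ell)\qquad\mbox{for all }t\in\mathbb R.$$
If $\ell_0$ is small, the whole path therefore lies in $U$. By \eqref{derivs}, $\Re\omega$ increases along it at a rate of at least $\frac12$. So the path contains a point $Z$ with $\Re\omega(Z)=0$.

We now open the node. By \eqref{derivs} there is a smooth function $\xi$ on $U$, with $|\xi|=1$ and $\xi=1+O(\ell)$, such that
$$d\omega(\xi\nu)=-i\,|d\omega(\nu)| .$$
Follow the flow line of the vector field $\xi\nu$ from $Z$. This field has Teichm\"uller norm at most one, so the flow line is defined until it leaves $U$. Along it $\Re\omega=0$, and for $\ell_1$ small
\begin{equation}\label{speed}
-3m\le\frac{d}{dt}\Im\omega\le-m .
\end{equation}
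By \eqref{window} we have $c=2m/\Im\omega=2+O(\ell)$, and Lemma \ref{mean} gives
$$\langle q_M\rangle=\frac32+O(\ell).$$
We fix $\ell_1$ small enough that the estimates above hold and that $\Re(\xi\langle q_M\rangle)\ge\frac32-\eta$. Combining \eqref{dE}, \eqref{pairing} and \eqref{qF}, we get
$$\frac{dE}{dt}=(\pi-2\ell)\,\ell\,\Re\big(\xi\langle q_F\rangle-\xi\langle q_M\rangle\big)\le-\eta\,\ell=-\frac{\pi\eta}{m}.$$
On the other hand, \eqref{window} and \eqref{speed} give $\frac{d}{dt}(1/\Im\omega)\le3/m$. Therefore
$$E+\frac{\eta}{\Im\omega}$$
is non-increasing along the flow line.

As $m>\pi/\ell_1$ on $U$, \eqref{speed} shows that the flow line leaves $U$ in finite time. Since $E$ is decreasing, it does so at a point $X'$ where $\alpha$ has length $\ell_1$. There $\Im\omega\le\pi/\ell_1+A$, while at $Z$ we have $\Im\omega\ge\pi/\ell_X(\alpha)$. Hence
$$E(X')\le E(X)+O\big(\sqrt{\ell_X(\alpha)}\big)-\frac{\eta}{\pi/\ell_1+A}.$$
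We let $\delta$ be half of the last fraction and choose $\ell_0$ accordingly. \eproof

\subsubsection*{Changing the filling}

Let $\alpha$ be a curve on $\Sigma$. Push it into the interior of $N$ and remove a regular neighborhood to obtain $\hat N$. By Thurston's hyperbolization theorem and the deformation theory of Kleinian groups, for each $X$ there is a geometrically finite structure $\hat M_X$ on $\hat N$ with the same conformal boundary as $M_X$. Its only cusp is the new torus.

There is an annulus in $\hat N$ joining $\alpha\subset\Sigma$ to a slope on this torus, which we also call $\alpha$. Twisting along the annulus restricts to $T_\alpha$ on $\Sigma$ and changes the meridian by $\pm\alpha$. The manifolds $M_{T_\alpha^kX}$, $k\in\mathbb Z$, are therefore the Dehn fillings of $\hat M_X$, with fixed conformal boundary, along the slopes that meet $\alpha$ once. The core of each filling is homotopic to $\alpha$.

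The {\em normalized length} of a slope is its length on the cusp torus scaled to have unit area. If $L_k$ is the normalized length of the $k$th slope, then
\begin{equation}\label{normalized}
L_k^2=\frac{|\hat\omega+k|^2}{\Im\hat\omega}
\end{equation}
for a point $\hat\omega$ in the upper half plane, the shape of the cusp. In the appendix we prove:

\begin{prop}\label{filling}
There is a universal $L_*>0$, and for each $X$ a number $\hat V(X)$, such that the following holds. If $L_k\ge L_*$ then $\alpha$ has length at most $4\pi/L_k^2$ in $M_{T^k_\alpha X}$, and
$$\frac{\pi^2}{2L_k^2}\le\hat V(X)-V_R(M_{T^k_\alpha X})\le\frac{2\pi^2}{L_k^2}.$$
\end{prop}

\begin{prop}\label{untwist}
Let $\alpha$ be free and let $X^n$ be a sequence with $E(X^n)$ bounded. Assume that $\ell_{X^n}(\alpha)$ is bounded away from zero and that $\pi_\alpha(X^n)$ leaves every bounded set. Then there are $\delta>0$ and integers $j_n$ such that $E(T_\alpha^{j_n}X^n)\le E(X^n)-\delta$ for all large $n$.
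\end{prop}

\pf Let $S$ be the component containing $\alpha$. Choose $k_n$ so that $\pi_\alpha(T_\alpha^{k_n}X^n)$ stays bounded. Then $|k_n|\to\infty$.

Let $k\in\{k_n-1,k_n,k_n+1\}$ and $Z=T_\alpha^kX^n$. We claim that every term in Theorem \ref{lengthbound} is bounded, independently of $n$, for the cover $Q(Z_S,\sigma_S(Z))$. In (I) and (II) we have $\sigma_S(Z)=\sigma_S(X^n)$, and in (III) both points lie in a fixed compact set. So $\alpha$ is steady on the points $\sigma_S(Z)$. It is steady on the points $Z_S$ by the choice of $k_n$. This bounds the first three terms. If $W$ is non-annular and $\alpha\subset\partial W$, then $T_\alpha$ does not change projections to $W$. The last term is therefore bounded by Lemma \ref{sublevel} and \eqref{nonannular}, which proves the claim.

It follows that the length of $\alpha$ in $M_Z$ is bounded away from zero. Let $L_{n,k}$ and $\hat\omega_n$ be the normalized lengths and the cusp shape for $\hat M_{X^n}$. By Proposition \ref{filling} there is a constant $K$ with $L_{n,k}^2\le K$ for these three values of $k$.

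Write $\hat\omega_n+k_n=x+iy$. By \eqref{normalized}, $x^2+y^2\le Ky$, so $y\le K$ and $|x|\le K$. One of $|x+1|$ and $|x-1|$ is at least $1$, so also $y\ge1/K$. Therefore there is a $K'$, independent of $n$, such that for all $k$
$$\frac{1+(k-k_n)^2}{K'}\le L_{n,k}^2\le K'\left(1+(k-k_n)^2\right).$$
In particular $L_{n,0}\to\infty$. We can also fix an integer $j$ and a constant $L'$ such that, with $j_n=k_n+j$, we have $L_*\le L_{n,j_n}\le L'$ for all $n$. Applying Proposition \ref{filling} to both fillings gives, for large $n$,
$$V_R(M_{T_\alpha^{j_n}X^n})-V_R(M_{X^n})\le\frac{2\pi^2}{L_{n,0}^2}-\frac{\pi^2}{2(L')^2}.$$
The first term on the right tends to zero. As $\Ext(F)$ is $T_\alpha$-invariant, the result follows. \eproof

\section{Realization}

\noindent{\bf Proof of Theorem \ref{minimum}:}
Assume that $F$ is admissible. By Lemma \ref{sublevel}, $\inf E$ is finite. Let $X^n$ be a sequence with $E(X^n)\to\inf E$, and suppose that it has no convergent subsequence. Then one of the two alternatives of Proposition \ref{escape} holds along a subsequence. We apply Proposition \ref{open} in the first case and Proposition \ref{untwist} in the second. Either way, we obtain a $\delta>0$ such that $\inf E\le E(X^n)-\delta$ for all large $n$ in the subsequence, a contradiction. So a subsequence converges, and its limit is a minimum of $E$.

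Conversely, a minimum is a critical point. By \eqref{dE} it realizes $F$, and then $F$ is admissible by Proposition \ref{necessary}.

Now assume that we are in setting (I). By Gardiner-Masur \cite{GM} there is a surface $Z$ with a holomorphic quadratic differential whose horizontal and vertical foliations are $F_+$ and $F_-$. Then
$$\Ext_Z(F_+)=\Ext_Z(F_-)=i(F_+,F_-).$$
The Fuchsian manifold $Q(Z,Z)$ has zero renormalized volume, so $\inf E\le i(F_+,F_-)$. At a minimum $q_M=q_F$, and the value of $E$ there is $V_R(M)+\frac12\int|q_M|$. \eproof

\noindent{\bf Proof of Theorems \ref{main} and \ref{acyl}:}
Admissibility is necessary by Proposition \ref{necessary}. If $F$ is admissible then $E_F$ has a minimum by Theorem \ref{minimum}. By \eqref{dE}, the corresponding manifold has foliation at infinity $F$. \eproof

\appendix
\section{Appendix: A Dehn filling estimate}

In this appendix we prove Proposition \ref{filling}. For finite volume manifolds the corresponding estimate is due to Neumann-Zagier \cite{NZ} and, with uniform constants, to Hodgson-Kerckhoff \cite{HK}. We follow the argument of \cite{HK}, with $V_R$ in place of volume. It uses their cone-deformation theorem, as extended to geometrically finite manifolds by Bromberg and Magid.

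\begin{theorem}[\cite{HK,Brm,Mag}]\label{cone}
There is a universal $L_*$ such that the following holds. Let $\hat M$ be a geometrically finite hyperbolic 3-manifold whose only cusp has rank two, and fix a slope of normalized length $L\ge L_*$. Then the filled manifold has a smooth family $M_\theta$, $0<\theta\le2\pi$, of geometrically finite hyperbolic cone structures, with cone angle $\theta$ along the core of the filling, such that:
\begin{itemize}
\item each $M_\theta$ has the same conformal boundary as $\hat M$;
\item as $\theta\to0$, the $M_\theta$ converge geometrically to $\hat M$ and their projective boundaries converge to that of $\hat M$;
\item the length $l(\theta)$ of the core satisfies $\theta/(2L^2)\le l(\theta)\le2\theta/L^2$.
\end{itemize}
\end{theorem}

We recall the definition of renormalized volume from \cite{KS}. Let $\rho$ be the hyperbolic metric on the conformal boundary. For $r$ large, the Epstein surfaces of $e^{2r}\rho$ bound a convex submanifold $N_r$. If $H$ is the mean curvature of $\partial N_r$, then
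$$V_R=\operatorname{vol}(N_r)-\frac12\int_{\partial N_r}H\,dA+r\pi\chi(\partial N_r),$$
and this does not depend on $r$. The Epstein surfaces depend only on the projective boundary. The same formula therefore defines $V_R(M_\theta)$. It also defines $V_R(\hat M)$, where $N_r$ contains the cusp and has finite volume.

\medskip
\noindent{\bf Proof of Proposition \ref{filling}:}
Let $\hat V(X)=V_R(\hat M_X)$. Apply Theorem \ref{cone} to $\hat M_X$ and the $k$th slope. Then $M_{2\pi}=M_{T_\alpha^kX}$, and the bound on the length of $\alpha$ is the last item of that theorem. As the projective boundaries form a compact family, we can use the same $r$ for all $\theta$.

By the Schl\"afli formula, the derivative of $\operatorname{vol}(N_r)$ with respect to $\theta$ is a sum of two terms. The singular locus contributes $-\frac12l(\theta)$; see \cite{CHK}. The smooth boundary contributes an integral over $\partial N_r$ that involves only its fundamental forms and their variations \cite{RS}.

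Krasnov and Schlenker \cite{KS} prove Theorem \ref{variational} by adding to this integral the variation of $-\frac12\int H\,dA$. They show that the sum is the pairing of the Schwarzian with the variation of the conformal boundary. Their computation takes place in the ends, so it applies without change to $M_\theta$. Here the conformal boundary is fixed and the pairing is zero. Therefore
$$\frac{d}{d\theta}V_R(M_\theta)=-\frac12\,l(\theta).$$

Next we check that $V_R(M_\theta)\to V_R(\hat M_X)$ as $\theta\to0$. The boundary terms converge because the projective boundaries do. For the volume, remove from $\hat M_X$ a cusp neighborhood whose boundary has small area $a$. It has volume $a/2$. By geometric convergence, the rest of $N_r$ is approximated by the complement of a tube about the singular locus of $M_\theta$, and the boundary of this tube has area tending to $a$. A tube has volume at most half the area of its boundary. Since $a$ is arbitrary, the volumes converge.

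Integrating, we obtain
$$\hat V(X)-V_R(M_{T_\alpha^kX})=\frac12\int_0^{2\pi}l(\theta)\,d\theta .$$
By the bounds on $l(\theta)$, this lies between $\pi^2/(2L_k^2)$ and $2\pi^2/L_k^2$. \eproof

\end{document}
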